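# The twisted Hochschild and cyclic homology of quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the twisted Hochschild, cyclic and periodic cyclic homology of the quantized coordinate ring $\mathcal O_q(G)$, for every simply connected semisimple group $G$, every real $q>0$ with $q\ne1$, and every twist by the torus $T\times T$. Each weight space of the Hochschild homology is the regraded cohomology of an explicit variety of intersecting Schubert cells. The periodic theory is the cohomology of the fixed locus of the twist on the classical group.

## 1. Results

### Setting

Let $G$ be a simply connected complex semisimple group of rank $m$. Let $T$ be a maximal torus, $\Pi$ the weight lattice, $\Phi\supset\Phi^+$ the roots and $W$ the Weyl group. Fix $q>0$, $q\neq1$. Write $t^\mu$ for the value of $\mu\in\Pi$ at $t\in T$, and define $q^\lambda\in T$ by $(q^\lambda)^\mu=q^{(\lambda,\mu)}$.

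Let $U$ be the Drinfeld–Jimbo algebra with generators $E_i,F_i,K_\mu$ ($\mu\in\Pi$) and coproduct $E_i\mapsto E_i\otimes1+K_{\alpha_i}\otimes E_i$. Let $\mathcal C$ be its category of finite-dimensional type 1 modules. The algebra $A=\mathcal O_q(G)$ is spanned by the matrix coefficients $c_{\xi,v}$ of the modules $X\in\mathcal C$. It is graded by $\Pi\times\Pi$, with $c_{\xi,v}\in A_{\mu,\mu'}$ for $\xi\in(X_\mu)^*$ and $v\in X_{\mu'}$. For $t,t'\in T$, let $\sigma=\sigma_{t,t'}$ be the automorphism acting on $A_{\mu,\mu'}$ by $t^{-\mu}t'^{\mu'}$.

The twisted rotation $a_0\otimes\dots\otimes a_n\mapsto\sigma(a_n)\otimes a_0\otimes\dots\otimes a_{n-1}$ defines operators $b,B$ on $\Omega_n=A\otimes(A/\mathbb C)^{\otimes n}$ with
$$b^2=B^2=0,\qquad bB+Bb=1-\sigma^{\otimes(n+1)}.$$
This is the mixed complex that motivated Krähmer and Madden [KM]. The weight spaces on which $\sigma\neq1$ are $b$-contractible. The remaining ones define the groups $HH^\sigma_*(A)=H_*(A,{}_\sigma A)$, $HC^\sigma_*(A)$ and $HP^\sigma_*(A)$ of Kustermans, Murphy and Tuset [KMT].

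### Previous results

- For $\sigma=\mathrm{id}$ the groups were computed by Masuda, Nakagami and Watanabe [MNW] for $SL_2$, and by Feng and Tsygan [FT] for all $G$ in the formal setting.
- Hadfield and Krähmer [HK1, HK2] treated all torus twists for $SL_2$.
- In higher rank, twisted Poincaré duality [HK3, BZ] describes the top degree. For $SL_n$ and the modular twist, Launois and Lenagan [LL] found the next degree, and Kaygun and Sütlü [KS] found a direct summand.

To my knowledge the twisted groups had not been determined for any simple group of rank at least 2.

### The varieties

A *parameter* is a pair $p=(\mu,t)\in\Pi\times T$. We also write
$$p=(l,r),\qquad l=tq^{-\mu},\quad r=tq^{\mu}.$$
Both $l$ and $r$ lie in the coset $\Lambda=lq^{2\Pi}$. Let $\Phi_\Lambda=\{\alpha\in\Phi: l^\alpha\in q^{(\alpha,\alpha)\mathbb Z}\}$, and let $W_\Lambda$ be its Weyl group. For $k\in\Lambda$ and $\alpha\in\Phi_\Lambda$, define $n_\alpha(k)\in\mathbb Z$ by $k^\alpha=q^{(\alpha,\alpha)n_\alpha(k)}$.

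Let $\mathsf H$ be the connected reductive group with maximal torus $T$, roots $\Phi_\Lambda$ and the corresponding coroots. Let $\mathsf B,\mathsf B^-$ be the Borel subgroups for $\pm\Phi_\Lambda^+$, where $\Phi_\Lambda^+=\Phi_\Lambda\cap\Phi^+$. Let $\mathsf P_k\supset T$ be the parabolic subgroup with roots $\{\alpha:n_\alpha(k)\le0\}$.

Call $p'=(l',r')$ *linked* to $p$ if
$$p''=(l'',r''):=(wl',wr')\in W_\Lambda l\times W_\Lambda r$$
for some $w\in W$. In that case normalize $w$ by $w^{-1}\Phi^+_\Lambda\subset\Phi^+$. With a dot denoting conjugation, put
$$\mathcal Q(p,p')=\left\{(g,\mathsf P,\mathsf P'):\ g\in\mathsf H,\ \ \mathsf P\in\mathsf B\!\cdot\!\mathsf P_l\cap g\mathsf B^-\!\cdot\!\mathsf P_{l''},\ \ \mathsf P'\in\mathsf B\!\cdot\!\mathsf P_r\cap g\mathsf B^-\!\cdot\!\mathsf P_{r''}\right\}.$$

For a complex variety $X$, use the weight filtration to regrade its compactly supported cohomology:
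$$\mathcal H_n(X)=\bigoplus_i\big(\mathrm{gr}^W_{i-n}H^i_c(X,\mathbb C)\big)^*.$$
This satisfies the Künneth formula and is unchanged by affine space bundles. A connected linear algebraic group of rank $m$ has $\mathcal H_n=\bigwedge^n\mathbb C^m$ [D, §9.1].

### Main theorems

Let $\sigma=\sigma_{t,t'}$, $p=(\mu,t)$ and $p'=(\mu',t')$.

**Theorem A.** *If $p$ and $p'$ are linked, then for all $n$*
$$HH_n^\sigma(A)_{\mu,\mu'}\cong\mathcal H_n(\mathcal Q(p,p')).$$
*Otherwise this weight space is zero.*

**Theorem B.**

1. *In every weight $(\mu,\mu')\ne(0,0)$ the periodicity operator vanishes, so $HH_n^\sigma\cong HC_n^\sigma\oplus HC^\sigma_{n-1}$ in that weight.*
2. *In weight $(0,0)$, $HC^\sigma_*(A)$ is zero unless $t'\in Wt$. It is then the cyclic homology of the explicit bounded mixed complex (8) below.*
3. *Let $G^\sigma=\{g\in G:t^{-1}gt'=g\}$. Then $HP_*^\sigma(A)\cong H^*(G^\sigma,\mathbb C)$ as $\mathbb Z/2$-graded spaces. This is $\bigwedge\mathbb C^m$ if $t'\in Wt$, and zero otherwise.*

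By the duality of [BZ], Theorem A also computes the Hochschild cohomology $HH^*(A,A)$.

**Corollary C.**

1. *Suppose that for no root $\alpha$ and no integer $j\ge2$ does $t^\alpha$ or $t'^\alpha$ equal $q^{j(\alpha,\alpha)/2}$. Then $HH^\sigma_n(A)_{\mu,\mu'}$ is $\bigwedge^n\mathbb C^m$ if $p'\in Wp$, and zero otherwise.*
2. *For every open Richardson variety $R^\circ_{v,w}$ in the flag variety of $G$, some weight space of some $HH^\sigma_*(A)$ is $\bigwedge\mathbb C^m\otimes\mathcal H_*(R^\circ_{v,w})$.*

Part 1 includes the untwisted case. Part 2 explains the form of Theorem A. A closed formula for the dimensions would include one for the total Betti numbers of open Richardson varieties, hence for the total dimension of the Ext groups between Verma modules. Computing these groups is a classical open problem (see [GL]).

### Method and credit

The twisted complex comes from a projective resolution of a principal series module. We replace this resolution by a Rouquier complex and read the result as a weight spectral sequence.

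The first step refines [FT] and is related to [Bi, Sh]. The second adapts methods of Bernstein–Gelfand [BG], Soergel [So] and Fiebig [F]; for classical principal series compare [AL]. The third follows the geometric approach to link homology, as in [GL]. The homotopies in §7 are those of [GH].

## 2. Mixed complexes

For a mixed complex $M$ with $bB+Bb=0$, the groups $HC$ and $HP$ are the homology of $b+uB$ on $M((u))/uM[[u]]$ and on $M((u))$. The next lemma is the usual uniqueness of higher homotopies (compare [E]).

**Lemma 1.** *Let $\omega$ be a natural endomorphism of the identity of an abelian category. Let $M,M'$ be projective resolutions of the same object, each with an operator $B$ of degree one such that $B^2=0$ and $bB+Bb=\omega$. Then there is a series $\phi=\sum_{i\ge0} u^i\phi_i$ commuting with $D=b+uB$, where $\phi_i:M\to M'$ has degree $2i$ and $\phi_0$ is a homotopy equivalence. Hence any linear functor to vector spaces that kills $\omega$ takes $M$ and $M'$ to mixed complexes with the same $HC$ and $HP$.*

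*Proof.* Let $\phi_0$ lift the identity. Suppose that $e=D\phi-\phi D=u^ie_i+\cdots$ with $i\geq1$. Since $D^2=u\omega$ is central, $De+eD=0$. So $e_i$ is a cycle of degree $2i-1>0$ in $\operatorname{Hom}(M,M')$. This complex is exact in positive degrees, so we can change $\phi_i$ to remove $e_i$. The last claim follows by filtering by powers of $u$. ∎

**Proof of Theorem B(1).** We may assume that $\sigma=1$ on $\Omega_{\mu,\mu'}$. Choose a one-parameter subgroup $\gamma(z)$ of $T\times T$ acting on this weight by $e^z$. On the fixed space $\Omega_{\mu,\mu'}$, form $D_z=b+uB$ for the twist $\sigma\gamma(z)$. Then $D_z^2=u(1-e^z)$. Differentiating at $z=0$ gives
$$D_0D_0'+D_0'D_0=-u.$$
So $u$ is null-homotopic, and Connes' long exact sequence breaks into short exact sequences. ∎

These homotopies also show that the sum of all nonzero weights contributes nothing to $HP^\sigma$.

## 3. The twisted complex as a resolution

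The *tube category* $\mathcal T$ has the same objects as $\mathcal C$, and
$$\mathcal T(V,V')=\int^{X\in\mathcal C}\operatorname{Hom}_U(X\otimes V,V'\otimes X)=\bigoplus_{X\text{ simple}}\operatorname{Hom}_U(X\otimes V,V'\otimes X).$$
Composition is $[g][f]=[(g\otimes1)(1\otimes f)]$. We extend $\mathcal T(V,-)$ to infinite direct sums. The identity of $X\otimes V\otimes X$ represents a *rotation* $V\otimes X\to X\otimes V$ in $\mathcal T$. For $V=\mathbb C$ the rotations form a natural automorphism $\varsigma$ of the identity of $\mathcal T$.

Let $x_i,x^i$ be dual weight bases of $X$ and $X^*$. For $t\in T$ put
$$j_t(V)=V,\qquad j_t[f](v)=\sum_i(1\otimes x^i)f(tx_i\otimes v).$$
This is a functor from $\mathcal T$ to vector spaces. It sends rotation to $v\otimes x\mapsto tx\otimes v$. It preserves weights, so it is the direct sum of the functors
$$j_p(V)=V_\mu,\qquad p=(\mu,t).$$
On $j_p$, the element $\varsigma$ acts by $t^\mu$. Let $I_p=j_p^*$ be the dual contravariant functor. These are the principal series.

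Let $U$ act on $A$ by $a\cdot c_{\xi,v}=c_{\xi,av}$. Then $A$ is a $U$-module algebra, and $\sigma_{t,1}$ is $U$-linear. The usual formulas make $A^{\otimes(\bullet+1)}$ a paracyclic object over $\mathcal T$, whose cyclic operator is rotation followed by $\sigma_{t,1}$ on the first factor. Its normalized complex of projective functors $\mathcal T(-,\Omega_\bullet)$ is graded by the first weight. Let $\mathcal B^p$ be the part of weight $\mu$. On it,
$$bB+Bb=1-t^{-\mu}\varsigma .$$
By construction, applying $j_{p'}$ to the representing objects gives
$$j_{p'}(\mathcal B^p)=(\Omega_{\mu,\mu'},b,B)\quad\text{for the twist }\sigma_{t,t'}.\tag{1}$$

**Proposition 2.** *$\mathcal B^p$ is a projective resolution of $I_p$. Hence $HH^\sigma_*(A)_{\mu,\mu'}=\operatorname{Tor}^{\mathcal T}_*(I_p,j_{p'})$.*

*Proof.* The counit $\epsilon$ gives $\operatorname{Hom}_U(V,A\otimes V')\cong\operatorname{Hom}_{\mathbb C}(V,V')$. By the Peter–Weyl decomposition, the map
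$$[f]\mapsto\Big(v\mapsto\sum_i(\epsilon\otimes1\otimes c_{x^i,-})f(x_i\otimes v)\Big)$$
is therefore an isomorphism $\mathcal T(V,A\otimes A^{\otimes n})\cong V^*\otimes A^{\otimes n}\otimes A$.

Under this isomorphism the first face applies $\epsilon$ to $a_1$, and the middle faces multiply neighbours. The last face sends $a_n\otimes c$ to $\sigma_{t,1}(a_n)c$. To see this, note that rotation replaces $X$ by $X'\otimes X$, where $a_n\in X'\subset A$, and that $c_{\epsilon\sigma_{t,1},a}=\sigma_{t,1}(a)$ for $a\in A$.

We obtain $V^*$ tensored with the bar resolution of the trivial module. Its homology is $V^*$, in degree zero. The augmentation $c_{\xi,v}\mapsto\xi(tv)$ corresponds to $[f]\mapsto\epsilon\circ j_t[f]$. This is natural on $\mathcal T$ and maps weight $\mu$ to $(V_\mu)^*$. ∎

## 4. Category $\mathcal O$

### Quoted results

Fix a coset $\Lambda\in T/q^{2\Pi}$. Choose a coset of $q^\Pi$ that $a\mapsto a^2q^{2\rho}$ maps bijectively onto $\Lambda$. For $k=a^2q^{2\rho}\in\Lambda$, let $\bar\Delta(k)$ be the Verma module of highest weight $a$, and let $L(k)$ be its simple quotient.

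Let $\prec$ be the order generated by $s_\alpha k\prec k$ for $\alpha\in\Phi_\Lambda^+$ with $n_\alpha(k)>0$. Each $W_\Lambda$-orbit has a largest element, called *dominant*, and a smallest one, called *antidominant*.

We use the following theorems. For positive real $q$ they are proved in [VY]. The third is essentially due to Joseph and Letzter [JL].

* **(I1)** The centre of $U$ is $Z=\mathbb C[T]^W$, a polynomial ring. It acts on $\bar\Delta(k)$ by evaluation at $k$.
* **(I2)** $[\bar\Delta(k):L(k')]\ne0$ if and only if $k'\preceq k$, and then $\bar\Delta(k')$ embeds in $\bar\Delta(k)$.
* **(I3)** The matrix coefficients of the double braiding identify $\bigoplus_XX^*\otimes X$ with the ad-locally finite part $\mathcal F\subset U$. Multiplication gives $\mathcal F\cong\mathbb H\otimes Z$ for a submodule $\mathbb H$ that contains each simple $V$ with multiplicity $\dim V_0$. The annihilator in $\mathcal F$ of a Verma module is generated by its intersection with $Z$.

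Let $S=\mathbb C[[\mathfrak t]]$ be the completed local ring of $T$ at $1$, and let $\mathbf e\in T(S)$ be the tautological point. Write $S_k$ for $S$ regarded as a $Z$-algebra through $z\mapsto z(k\mathbf e)$. Multiplying highest weights by $\mathbf e^{1/2}$ gives deformed Verma modules $\Delta(k)$ and their duals $\nabla(k)$. They lie in the deformed category $\mathcal O$ of finitely generated, $U^+$-locally finite weight modules over $U\otimes S$.

For $N\in\mathcal O$, let $\mathrm{gr}_kN$ be the weight space of $N/\sum F_iN$ at the highest weight of $\Delta(k)$. The following facts are formal consequences of the triangular decomposition and (I2), with the usual proofs ([H, Ch. 3], [So], [F]).

* $\mathcal O$ is a direct sum of blocks indexed by the $W_\Lambda$-orbits in $\Lambda$.
* $L(k)$ has a projective cover $P(k)$ with a Verma flag, and $(P(k):\Delta(k'))=[\bar\Delta(k'):L(k)]$. For dominant $k$, $P(k)=\Delta(k)$.
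* If $P$ is projective and $N$ is $S$-free, then $\operatorname{Hom}(P,N)$ is finite free over $S$ and commutes with reduction modulo ideals of $S$.
* $\operatorname{Ext}^1(\Delta(k),\Delta(k'))=0$ unless $k\prec k'$.
* If $N$ has a Verma flag, then $\operatorname{Hom}(N,\nabla(k))=\operatorname{Hom}_S(\mathrm{gr}_kN,S)$, and the higher Ext groups vanish.

The central characters $z\mapsto z(k\mathbf e)$ are pairwise distinct. Hence over $\operatorname{Frac}S$ every Verma flag splits canonically into isotypic sums of simple Verma modules. We call this the *generic* splitting.

### Soergel's functor

Put
$$\mathbb V=\bigoplus_{k\text{ antidominant}}\operatorname{Hom}(P(k),-).$$
This is an exact functor from $\mathcal O$ to $Z\otimes S$-modules.

Each Verma module contains the antidominant Verma module of its block, which is simple. That module has multiplicity exactly one, because Kostant's partition function grows polynomially. Thus $\mathbb V\Delta(k)\cong S_k$.

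**Lemma 3.** *$\mathbb V$ is fully faithful on modules with a Verma flag.*

*Proof.* By the generic splitting this holds over $\operatorname{Frac}S$. Since $S$ is factorial, it suffices to prove the following: if $d\in S$ is prime and $g:N\to N'$ has $\mathbb Vg\equiv0\pmod d$, then $g\equiv0\pmod d$.

The image of $N$ in $N'/dN'$ is killed by $\mathbb V$. If it is nonzero, it contains a highest weight vector. The module $N'/dN'$ is free over the domain $U^-\otimes S/d$, so this vector generates some $\Delta(k)/d\Delta(k)$. But $\mathbb V$ does not kill that module. ∎

### Translation

Let $k_1\in\Lambda$ be antidominant. Since $G$ is simply connected, the stabilizer $W_1$ of $k_1$ in $W$ is generated by the $s_\alpha$ with $k_1^\alpha=1$. It is thus a standard parabolic subgroup of $W_\Lambda$. The map $z\mapsto z(k_1\mathbf e)$ identifies the completion of $Z$ at $k_1$ with $S^{W_1}$. So on the block of $k_1$, the functor $\mathbb V$ takes values in $(S^{W_1},S)$-bimodules.

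Let $R_w$ be the $S$-bimodule with a free generator $1_w$ and relation $1_wf=w(f)1_w$. Then $\mathbb V\Delta(wk_1)$ is the restriction of $R_{w^{-1}}$. We write $\otimes_S$ as juxtaposition.

Fix an antidominant $k_0\in\Lambda$ with trivial stabilizer. Write $k_i=\zeta q^{2\lambda_i}$, with $\zeta$ in the compact torus and $\lambda_i$ real. Tensor with the simple module of extremal weight $\lambda_1-\lambda_0$, or with its dual, and project to a block. This gives biadjoint exact functors $\mathrm{on}$, from the block of $k_0$ to that of $k_1$, and $\mathrm{out}$, in the other direction.

For $w\in W_\Lambda$ we have $|w\lambda_1-\lambda_0|\geq|\lambda_1-\lambda_0|$, with equality only if $w\lambda_1=\lambda_1$. It follows as usual that $\mathrm{on}\,\Delta(wk_0)=\Delta(wk_1)$, and that $\mathrm{out}\,\Delta(wk_1)$ has a flag with factors $\Delta(wvk_0)$ for $v\in W_1$. The same holds for $\nabla$.

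Let $s=s_\alpha$ be a simple reflection of $W_\Lambda$. Since $\langle\Pi,\alpha^\vee\rangle=\mathbb Z$, we can choose $k_1$ with $W_1=\{1,s\}$. For this choice put $\theta_s=\mathrm{out}\circ\mathrm{on}$. Also put $B_s=S\otimes_{S^s}S$.

**Lemma 4.** *For every $k_1$, the functor $\mathbb V\circ\mathrm{on}$ is $\mathbb V$ followed by restriction to $S^{W_1}$. Moreover $\mathbb V\theta_s\cong B_s\mathbb V$.*

*Proof.* By adjunction, the projective $\mathrm{out}\,P(k_1)$ has a Hom space of rank one into every Verma module of the block. So it is isomorphic to $P(k_0)$, and $\mathbb V\circ\mathrm{on}\cong\mathbb V$. The two actions of $S^{W_1}$ agree on Verma modules. By the generic splitting they agree on projectives, and hence everywhere.

Now let $W_1=\{1,s\}$. The unit of adjunction gives a natural map
$$\phi:S\otimes_{S^s}\mathbb VN\to\mathbb V\,\mathrm{out}\,N.$$
By exactness it suffices to show that $\phi$ is bijective for $N=\Delta(wk_1)$. Adjunction also gives a map $\psi:\mathrm{out}\,N\to\Delta(wk_0)\oplus\Delta(wsk_0)$. For suitable generators, $\mathbb V\psi\circ\phi$ sends
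$$1\otimes1\mapsto(1,1),\qquad\alpha\otimes1\mapsto(w\alpha,-w\alpha).$$
Its determinant is prime, so either $\phi$ or $\mathbb V\psi$ is invertible.

By (I2) and a comparison of characters, $\mathrm{on}$ kills the simple quotient of the higher of the two Verma modules. So $\mathrm{out}\,N$ has no nonzero map to that quotient, and $\psi$ is not invertible. By Lemma 3, neither is $\mathbb V\psi$. ∎

The Rouquier complex [R] is
$$F_s=(S\xrightarrow{\ \delta\ }B_s),\qquad\delta(1)=\alpha\otimes1+1\otimes\alpha,$$
in homological degrees $1$ and $0$. For $w\in W_\Lambda$, let $F_w$ be the product along a chosen reduced word.

By Lemmas 3 and 4, $\delta$ lifts to a natural map $\eta:\mathrm{id}\to\theta_s$ on projectives, and hence on the whole block. Thus $F_w$ lifts to a complex $\Theta_w$ of exact functors. Put $\Delta_w=\Delta(w^{-1}k_0)$ and $\nabla_w=\nabla(w^{-1}k_0)$, so that $\mathbb V\Delta_w=R_w$. Let $w_0$ be the longest element of $W_\Lambda$.

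**Lemma 5.** *$\Theta_w\Delta_{w_0}$ is a resolution of $\Delta_{ww_0}$. The complex $\Theta_w\Delta_1$ is a resolution of $\nabla_w$ by modules that have both Verma and dual Verma flags.*

*Proof.* For $sw>w$ the flags above give exact sequences
$$0\to\Delta_{sw}\to\theta_s\Delta_{sw}\to\Delta_w\to0,\qquad0\to\nabla_w\to\theta_s\nabla_w\to\nabla_{sw}\to0.$$
If $N$ is either left-hand term, then $\operatorname{Hom}(N,\theta_sN)=\operatorname{End}(\mathrm{on}\,N)=S$. Both the inclusion and $\eta_N$ are nonzero modulo the maximal ideal, so they differ by a unit. Now induct on length, using $\Delta_1=\nabla_1$. ∎

## 5. A finite resolution of the principal series

### The action of $\mathcal T$ on $\mathcal O$

Use the braiding $c=\mathrm{flip}\circ\mathcal R$, where $\mathcal R$ is $q^{(\mathrm{wt},\mathrm{wt})}$ times a series in $U^-\otimes U^+$ with constant term $1$. For $f:X\otimes V\to V'\otimes X$ and $N\in\mathcal O$, define a morphism $f_N:V\otimes N\to V'\otimes N$, natural in $N$, by the partial quantum trace
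$$f_N=\sum_i(x^i\otimes1)\,c_{V'\otimes N,X}\,(1\otimes c_{X,N})\,(f\otimes1)\,(K_{2\rho}x_i\otimes-).$$
This is the usual action of annular tangles around the strand $N$.

The ring $Z$ acts centrally on $\mathcal T$ in two ways.

* The *left* action is $\operatorname{ch}X\mapsto[c_{X,V}]$. It becomes the action of the centre on $V\otimes N$.
* The *right* action is $\operatorname{ch}X\mapsto[c_{V,X}^{-1}]$. It becomes the action of the centre on $N$.

Tensor products over $Z$ refer to the right action.

**Lemma 6.**

1. *For $p=(\mu,t)=(l,r)$ we have $\mathrm{gr}_r(V\otimes\Delta(l))=V_\mu\otimes S$, and $f_{\Delta(l)}$ acts on it by $j_{(\mu,t\mathbf e)}[f]$.*
2. *For dominant $l$, $\ \mathcal T(V,V')\otimes_ZS_l\cong\operatorname{Hom}(V\otimes\Delta(l),V'\otimes\Delta(l))$.*

*Proof.* (1) Let $v_+\in\Delta(l)$ be the generator, of weight $a\mathbf e^{1/2}$. The identification is $v\mapsto v\otimes v_+$. In the first braiding only the diagonal term acts on $v_+$. In the second, only the diagonal term survives modulo the images of the $F_i$. So a vector $x_i$ of weight $\lambda$ contributes the factor $(q^{2\rho}a^2\mathbf e\,q^\mu)^\lambda=(t\mathbf e)^\lambda$.

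(2) Duality, the braiding and (I3) identify $\mathcal T(V,V')$ with $\operatorname{Hom}_U(V,V'\otimes\mathcal F)$. Under this identification, $f_N$ is given by the action of $\mathcal F$ on $N$. The left side is free of rank $\dim(V^*\otimes V')_0$ by (I3). The right side is free of the same rank, by projectivity and the generic splitting. By (I3) the map is injective modulo the maximal ideal, so it is an isomorphism. ∎

Fix $\chi\in T/W$, and let $\hat Z$ be the completion of $Z$ at $\chi$. Let $\mathcal P$ be the idempotent completion of $\mathcal T\otimes_Z\hat Z$. For each $l\in\chi$ we get a functor $Y\mapsto Y\Delta(l)$ on $\mathcal P$, and
$$j_{(l,r)}(Y)=\mathrm{gr}_r(Y\Delta(l))\otimes_S\mathbb C.\tag{2}$$

Let $l^+\in\chi$ be dominant. By Lemma 6(2) and lifting of idempotents, $Y\mapsto Y\Delta(l^+)$ is a bijection from isomorphism classes in $\mathcal P$ to isomorphism classes of summands of the modules $V\otimes\Delta(l^+)$.

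**Proposition 7.** *There is a fully faithful $Z\otimes\hat Z$-linear functor $\mathbb W$ from $\mathcal P$ to $Z\otimes\hat Z$-modules, with natural isomorphisms*
$$\mathbb WY\otimes_{\hat Z}S_l\cong\mathbb V(Y\Delta(l))\quad\text{for all }l\in\chi.\tag{3}$$

*Proof.* Fix a dominant $l^+\in\chi$, with coset $\Lambda$. If $k\in\Lambda$ is antidominant, then $L(k)$ is a dual Verma module. It is therefore a quotient of some $V\otimes\Delta(l^+)$. Hence $P(k)=Y_k\Delta(l^+)$ for some $Y_k\in\mathcal P$. Put $\mathbb W=\bigoplus_k\mathcal P(Y_k,-)$, summed over antidominant $k$.

Lemma 6(2) gives (3) for $l^+$. Full faithfulness follows from Lemmas 3 and 6(2), because $S$ is faithfully flat over $\hat Z$.

Next let $l\in W_\Lambda l^+$. The embedding $\bar\Delta(l)\subset\bar\Delta(l^+)$ induces an injection $\mathbb V(Y\bar\Delta(l))\to\mathbb V(Y\bar\Delta(l^+))$. For $Y=V$ both sides have dimension $\dim V$, so it is bijective for all $Y$. This gives (3) modulo the maximal ideal. Since $\mathbb W$ is a projective functor, the map lifts to a natural map (3). The lift is an isomorphism by Nakayama's lemma.

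It remains to show that the set $\{Y_k\}$ does not depend on the choice of the dominant $l^+\in\chi$. Let $Y$ be indecomposable, with $Y\Delta(l^+)=P(k)$. The support of $\operatorname{End}Y$ in $\operatorname{Spec}(Z\otimes\hat Z)$ has a preimage in $\operatorname{Spec}(Z\otimes S)$. That preimage is the union of the distinct graphs $\operatorname{Spec}S_{k'}$ for $k'\succeq k$. So the $Y_k$ with $k$ antidominant are exactly the indecomposable objects of maximal support. This description does not involve $l^+$. ∎

### The resolution

Let $p=(l,r)$ with $l\in\chi$. Write
$$r=xr_0,\qquad l=yl_0,$$
with $r_0,l_0$ antidominant and $x,y\in W_\Lambda$ of minimal length. Let $W_I,W_J$ be the stabilizers of $r_0,l_0$, and let $S^I,S^J$ be their rings of invariants. Let $K$ be the Koszul resolution of $\mathbb C$ over $S$. Define
$$C_p=F_{x^{-1}}\,K\,F_y.\tag{4}$$
We regard this as a complex of $(S^I,S^J)$-bimodules. It is then a complex of $Z\otimes\hat Z$-modules through $r_0$ and $l_0$.

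**Proposition 8.** *$C_p\cong\mathbb W\tilde C_p$ for a complex $\tilde C_p$ in $\mathcal P$, and $\mathcal P(-,\tilde C_p)$ is a projective resolution of $I_p$.*

*Proof.* Put $l^+=w_0l_0$. Let $\mathrm{out}$ go from the block of $l_0$ to that of $k_0$, and let $\mathrm{on}$ go from the block of $k_0$ to that of $r_0$. For a word $\underline w$ in the simple reflections, write $B_{\underline w}$ and $\theta_{\underline w}$ for the corresponding products.

*Step 1: the terms lie in the image of $\mathbb W$.* Choose $Y_1$ with $Y_1\Delta(l^+)=\mathrm{out}\,\Delta(l^+)$. By (3), $\mathbb WY_1$ is an $(S,S^J)$-bimodule that is free of rank $|W_J|$ over $S^J$. The two actions of $S^J$ on it agree, by the generic splitting. So it is a maximal Cohen–Macaulay $S$-module of rank one, and $\mathbb WY_1\cong S$.

Now choose $Y$ with $Y\Delta(l^+)=\mathrm{on}\,\theta_{\underline w}\,\mathrm{out}\,\Delta(l^+)$. By Lemma 4,
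$$\mathbb WY\otimes_{\hat Z}S_{l^+}\cong B_{\underline w}\otimes_{\hat Z}S_{l^+}.$$
Restricting scalars gives $(\mathbb WY)^{\oplus|W_J|}\cong B_{\underline w}^{\oplus|W_J|}$. By Krull–Schmidt, $\mathbb WY\cong B_{\underline w}$. Full faithfulness of $\mathbb W$ now gives $\tilde C_p$.

*Step 2: the factor $F_y$.* Let $Y\in\mathcal P$ be arbitrary and put $M=\mathbb WY$. The first resolution in Lemma 5 gives a map $F_y\to R_y$. By (3) and Lemmas 3 and 4, the induced map
$$\operatorname{Hom}(M,B_{\underline w}F_y)\to\operatorname{Hom}(M,B_{\underline w}R_y)$$
is obtained by applying $\operatorname{Hom}(Y\Delta(l^+),\mathrm{on}\,\theta_{\underline w}-)$ to that resolution. This functor is exact, so the map is a quasi-isomorphism. Hence so is
$$\operatorname{Hom}(M,F_{x^{-1}}F_y)\to\operatorname{Hom}(M,F_{x^{-1}}R_y).$$

*Step 3: the factor $F_{x^{-1}}$.* By (3) and Lemmas 3 and 4, the last complex is
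$$\operatorname{Hom}_{Z\otimes S}(M\otimes_{\hat Z}S_l,F_{x^{-1}})=\operatorname{Hom}(Y\Delta(l),\mathrm{on}\,\Theta_{x^{-1}}\Delta_1).$$
By Lemma 5, $\mathrm{on}\,\Theta_{x^{-1}}\Delta_1$ resolves $\nabla(r)$ by modules with dual Verma flags. So the displayed complex resolves the free module $\operatorname{Hom}_S(\mathrm{gr}_r(Y\Delta(l)),S)$.

All these maps are natural in $Y$ and linear for the middle copy of $S$. Tensor with $K$ and use (2). ∎

## 6. Proof of Theorem A

### Reduction to a complex of bimodules

Take $\chi=Wl$. If $l'\notin\chi$, the right action of $Z$ shows that the Tor groups in Proposition 2 vanish. Otherwise, flatness of $\hat Z$ and Proposition 8 give
$$HH^\sigma_*(A)_{\mu,\mu'}=H_*\big(j_{p'}(\tilde C_p)\big).\tag{5}$$

Let $Y$ be a term of $\tilde C_p$, and choose $v\in W$ with $vl'=l^+$. The generic eigenvalues of $Z$ on $\mathbb WY\otimes S_{l^+}$ are labelled by elements of $W_\Lambda r$. Those on $\mathbb WY\otimes S_{l'}$ are therefore labelled by elements of $v^{-1}W_\Lambda r$. By (2) and (3), $j_{p'}(Y)=0$ unless $vr'\in W_\Lambda r$. This proves the vanishing for unlinked parameters.

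Suppose now that $p$ and $p'$ are linked. The normalized element $w$ preserves positivity of the integral roots. Its action on $S$ therefore gives $C_{p'}\cong C_{p''}$, for corresponding choices of reduced words. Hence $j_{p'}\cong j_{p''}$ by Proposition 8.

Put $\bar p=w_0p''=(\bar yl_0,\bar xr_0)$, with $\bar x,\bar y$ minimal. For $(S^I,S^J)$-bimodules $M,N$, tensor over the two right actions and define
$$M\odot N=\{\xi\in M\otimes_{S^J}N:\ (f\otimes1)\xi=(1\otimes f)\xi\text{ for all }f\in S^I\}.$$

**Lemma 9.** *There is a quasi-isomorphism*
$$\mathcal M:=C_p\odot C_{\bar p}\longrightarrow j_{p'}(\tilde C_p)\tag{6}$$
*that vanishes on the terms of positive degree in $C_{\bar p}$.*

*Proof.* The function $\mathrm{ht}(k)=\sum_{\alpha\in\Phi^+_\Lambda}n_\alpha(k)$ is strictly increasing for $\prec$, and $\mathrm{ht}(w_0k)=-\mathrm{ht}(k)$.

Let $N$ have a Verma flag and put $E=\mathbb VN$. Let $E^{\geq h}$ be the intersection of $E$ with the sum of the generic eigenspaces of height at least $h$. Reordering the flag gives a natural isomorphism
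$$E^{\geq h}/E^{>h}\cong\bigoplus_{\mathrm{ht}(k)=h}\mathrm{gr}_kN.$$
These subquotients are free, so their $S$-duals are $(E^*)^{\le h}/(E^*)^{<h}$.

Let $M=\mathbb WY$ be a term of $C_p$, and put $M^\vee=\operatorname{Hom}_{S^J}(M,S^J)$. The bimodules $B_{\underline w}$ are self-dual, because $S$ is a Frobenius extension of $S^s$ and of $S^J$. So $M^\vee=\mathbb WY^\vee$ for some $Y^\vee\in\mathcal P$.

Apply the preceding discussion to $E=M\otimes S_{l''}$. The map $1\otimes w_0$ identifies $E^*$ semilinearly with $M^\vee\otimes S_{w_0l''}$, and it sends the eigenvalue $k$ to $w_0k$. By (2), $j_{p''}(Y)\cong I_{\bar p}(Y^\vee)$, naturally in $Y$. By Proposition 8, this space is resolved by $\operatorname{Hom}(M^\vee,C_{\bar p})=M\odot C_{\bar p}$. ∎

### Geometry

The complex $\mathcal M$ is the completion of a complex of finitely generated graded modules, defined in the same way from $\mathbb C[\mathfrak t]=H_T^*(\mathrm{pt})$. We show that the graded complex has homology $\mathcal H_*(\mathcal Q)$. Since this is finite-dimensional, completion does not change it. For the rest of this section, $S=\mathbb C[\mathfrak t]$.

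Let $\mathcal Y$ be the variety of galleries of Borel subgroups of $\mathsf H$
$$\mathsf B=\mathsf B_0\overset{x^{-1}}{\rightsquigarrow}\mathsf B_1\overset{y}{\rightsquigarrow}\mathsf B_2\sim\mathsf B_3\overset{\bar y^{-1}}{\rightsquigarrow}\mathsf B_4\overset{\bar x}{\rightsquigarrow}\mathsf B_5,$$
together with two vectors. The data are as follows.

* Each arrow is a chain along the chosen reduced word. Consecutive terms are equal or in the relative position given by the corresponding simple reflection.
* $\mathsf B_2$ and $\mathsf B_3$ lie in a common conjugate of $\mathsf P_{l_0}$.
* The two vectors lie in the fibres of $\mathsf H\times^{\mathsf B}\mathbb C^m$ at $\mathsf B_1$ and $\mathsf B_4$. Here $T$ acts on $\mathbb C^m$ by a basis of $\Pi$.

Consider the divisors on which two consecutive terms of a chain coincide, or one coordinate of one vector vanishes. For a set $D$ of these divisors, let $\mathcal Y_D$ be their intersection. It is a vector bundle over an iterated bundle of flag varieties.

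By the Borel presentation, $H_T^*(\mathcal Y_D)$ is the corresponding tensor product of bimodules $B_s$ and $S\otimes_{S^J}S$. Up to fixed nonzero scalars, the Gysin maps are $\delta$ for divisors of the first kind and multiplication by a basis weight for those of the second kind. With $D$ placed in degree $|D|$, the total complex of this cube is therefore $C_p\otimes_{S^J}C_{\bar p}$.

Let $\mathcal Z_D\subset\mathcal Y_D$ be the closed subvariety where $\mathsf B_5\subset\mathsf P_{r_0}$. Consider the Białynicki-Birula paving of the projective base of $\mathcal Y_D$, for a generic dominant cocharacter. The base point of $\mathsf H/\mathsf P_{r_0}$ is its own attracting cell. So $\mathcal Z_D$ and its complement are both paved by affine spaces.

Consequently the equivariant Borel–Moore group $H_j^T(\mathcal Z_D)$ is pure of weight $-j$. Also $H^T_*(\mathcal Z_D)$ is an $S$-direct summand of $H^T_*(\mathcal Y_D)$, which we identify with $H_T^*(\mathcal Y_D)$. By localization, this summand is generically spanned by the fixed points with $\mathsf B_5=w\cdot\mathsf B$ for $w\in W_I$. These are exactly the fixed points at which the two actions of $S^I$ agree. So $H^T_*(\mathcal Z_D)$ is the submodule on which those two actions agree.

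Let $\mathcal Z^\circ$ be the complement in $\mathcal Z_\emptyset$ of all the divisors. We have identified $\mathcal M$ with the first page of the Mayer–Vietoris spectral sequence
$$E^1_{n,j}=\bigoplus_{|D|=n}H^T_j(\mathcal Z_D)\ \Longrightarrow\ H^T_{n+j}(\mathcal Z^\circ).$$
This is a spectral sequence of mixed Hodge structures, as one sees on finite-dimensional approximations of the Borel construction. By purity it degenerates at $E^2$. Hence
$$H_n(\mathcal M)\cong\bigoplus_j\mathrm{gr}^W_{-j}H^T_{n+j}(\mathcal Z^\circ).\tag{7}$$

Let $\mathsf N,\mathsf N^-$ be the unipotent radicals of $\mathsf B,\mathsf B^-$. On $\mathcal Z^\circ$, the two vectors amount to lifts $g_1\mathsf N$ and $g_4\mathsf N$ of $\mathsf B_1$ and $\mathsf B_4$. The words are reduced, and $x,y,\bar x,\bar y$ are minimal coset representatives. So the rest of the gallery is determined by the two parabolics $\mathsf P\supset\mathsf B_2,\mathsf B_3$ and $\mathsf P'\supset\mathsf B_0,\mathsf B_5$.

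Let $\mathsf B_0$ vary and divide by $\mathsf H$. The only conditions on the parabolics are then
$$\mathsf P\in g_1\mathsf B\!\cdot\!\mathsf P_l\cap g_4\mathsf B\!\cdot\!\mathsf P_{w_0l''},\qquad\mathsf P'\in g_1\mathsf B\!\cdot\!\mathsf P_r\cap g_4\mathsf B\!\cdot\!\mathsf P_{w_0r''}.$$
Setting $g=g_1^{-1}g_4\dot w_0$ gives an isomorphism of quotient stacks
$$[\mathcal Z^\circ/\mathsf B]\cong[\mathcal Q(p,p')/(\mathsf N\times\mathsf N^-)].$$
Quotients by unipotent groups shift degree and weight by opposite amounts, which does not change $n$. So the right side of (7) is $\mathcal H_n(\mathcal Q(p,p'))$. With (5) and (6), this proves Theorem A. ∎

## 7. Cyclic homology in weight zero

### Proof of Theorem B(2)

Here $l=r=t$ and $l'=r'=t'$, so linkage means $t'\in Wt$. If this fails, the Hochschild homology vanishes, and so do $HC$ and $HP$. Assume $t'\in Wt$. Then $x=y$, $\bar x=\bar y$ and $l_0=r_0=\zeta q^{2\lambda}$, with $\zeta$ compact and $\lambda$ real. View $\lambda$ as a linear element of $S^I$. Let $\omega=\lambda_{\rm left}-\lambda_{\rm right}$ be the difference of its two actions on a bimodule.

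Let $s_1\cdots s_k$ be the concatenation of the words for $x^{-1}$ and $x$, with simple roots $\alpha_1,\dots,\alpha_k$. Let $\mathrm{mult}_i:B_{s_i}\to S$ be multiplication, regarded as an operator of degree one on the $i$-th Rouquier factor of $C_p$. Using Koszul signs, put
$$h=\sum_i\tfrac12\langle s_{i-1}\cdots s_1\lambda,\alpha_i^\vee\rangle\,\mathrm{mult}_i.$$
For linear $f$, the operator $\frac12\langle f,\alpha^\vee\rangle\mathrm{mult}$ is a null-homotopy of $f_{\rm left}-(sf)_{\rm right}$ on $F_s$. These expressions telescope, and $s_1\cdots s_k=1$. So $dh+hd=\omega$, and also $h^2=0$.

Define $\bar h$ on $C_{\bar p}$ in the same way. Then
$$\big(\mathcal M=C_p\odot C_{\bar p},\quad b=d\otimes1+1\otimes d,\quad B=h\otimes1-1\otimes\bar h\big)\tag{8}$$
is a mixed complex with $bB+Bb=0$. By Lemma 9 it maps quasi-isomorphically, as a mixed complex, to $j_{p'}(\tilde C_p,d,h)$.

We now compute $\varsigma$. Let $w\in W_\Lambda$ and $\nu=w\lambda-\lambda\in\mathbb Z\Phi_\Lambda$. By Lemma 6(1), $\varsigma$ acts on $\mathrm{gr}_{wl_0}(Y\Delta(l_0))$ by
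$$(l_0q^\nu\mathbf e)^\nu=\zeta^\nu q^{(w\lambda+\lambda,\,w\lambda-\lambda)}\exp(\nu)=\exp(w\lambda-\lambda).$$
By the generic splitting, $\mathbb W\varsigma=\exp\omega$ on the terms of $C_p$. So the operator $\frac{1-\exp\omega}{\omega}h$ on $\tilde C_p$ squares to zero and has anticommutator $1-\varsigma$ with $d$.

Lemma 1 compares this structure with $\mathcal B^p\otimes_Z\hat Z$. The functor $j_{p'}$ kills $1-\varsigma$ and $\omega$, so it takes our operator to $-j_{p'}(h)$. The sign is absorbed by $u\mapsto-u$. By (1), the complex (8) computes $HC_*^\sigma(A)_{0,0}$. ∎

### Proof of Theorem B(3)

Only weight zero contributes, so we may assume $t,t'\in\chi$. Put $\mathcal B=\mathcal B^{(0,t)}$.

Consider covariant functors $j$ on $\mathcal P$ that are killed by $1-\varsigma$ and by the maximal ideal of $\hat Z$. The mixed complex $j(\mathcal B)$ depends exactly on $j$. Write $HP(j)$ for its periodic homology.

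Fix a dominant $l^+\in\chi$. Each indecomposable object $Y_k$, with $Y_k\Delta(l^+)=P(k)$, determines a simple functor $\mathcal L_k$. The multiplicity of $\mathcal L_k$ in a functor $j$ is $\dim j(Y_k)$. The unit object $\mathbb C$ is $Y_{l^+}$.

*Claim: if $k\neq l^+$ and $\varsigma=1$ on $\mathcal L_k$, then $HP(\mathcal L_k)=0$.*

By (2) and reciprocity, $j_{(l^+,k)}$ contains $\mathcal L_k$ once. Its other composition factors are of the form $\mathcal L_{k'}$ with $k'\prec k$, so $k'\neq l^+$. The element $\varsigma$ acts on $j_{(l^+,k)}$ by a scalar, which must be $1$. This functor has nonzero weight, so $HP(j_{(l^+,k)})=0$ by (1) and Theorem B(1). The claim follows by induction on $k$.

Now consider the natural map $\mathcal T(\mathbb C,-)\otimes_Z\mathbb C_\chi\to j_{(0,t')}$. It is bijective on the unit object. Both functors have finite-dimensional values and $\varsigma=1$. Both have left central character $\chi$, so they have finite length. By the claim, the kernel and cokernel have zero $HP$. Hence
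$$HP^\sigma(A)\cong HP\big(\mathcal B(\mathbb C)\otimes_Z\mathbb C_\chi\big).$$

By Proposition 2 and (I3), $\mathcal B(\mathbb C)$ is a free resolution of $\mathbb C_\chi$ over the polynomial ring $Z$, and $bB+Bb=0$ on it. By Lemma 1 we may replace it by the Koszul resolution with $B=0$. This gives $HP^\sigma(A)\cong\bigwedge\mathbb C^m$.

Finally, $G^\sigma$ is empty unless $t'\in Wt$. In that case it is a coset of the centralizer of $t'$. By Steinberg's theorem this centralizer is connected and reductive of rank $m$. Its cohomology is therefore an exterior algebra on $m$ generators of odd degree. ∎

## 8. Proof of Corollary C

**(1)** For $\alpha\in\Phi_\Lambda$ we have $t^\alpha=q^{(\alpha,\alpha)(n_\alpha(l)+n_\alpha(r))/2}$. By hypothesis, no root has both $n_\alpha(l)>0$ and $n_\alpha(r)>0$. So the $\mathsf N$-orbit of $(\mathsf P_l,\mathsf P_r)$ has full dimension in the affine space $\mathsf B\cdot\mathsf P_l\times\mathsf B\cdot\mathsf P_r$. Unipotent orbits in affine varieties are closed, so the orbit is the whole space. The same holds for $\mathsf N^-$ and $p''$.

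Orbit maps of unipotent groups have sections. Hence $\mathcal Q$ is the product of an affine space with
$$\{g\in\mathsf H:\ g\cdot(\mathsf P_{l''},\mathsf P_{r''})=(\mathsf P_l,\mathsf P_r)\}.$$
By conjugacy of maximal tori, this set is empty unless $p''\in W_\Lambda p$. In that case it is a coset of the connected group $\mathsf P_l\cap\mathsf P_r$, which has rank $m$. Now apply Theorem A.

**(2)** Take $l=l'=q^{-2\rho}$, $r=q^{-2w\rho}$ and $r'=q^{-2v\rho}$. Then $\mathsf H=G$, and the condition on $\mathsf P$ says that $g\in\mathsf B\mathsf N^-$. Thus
$$\mathcal Q\cong\mathsf B\times\mathsf N^-\times(\mathsf Bw\mathsf B/\mathsf B\cap\mathsf B^-v\mathsf B/\mathsf B).$$
Apply Theorem A and the Künneth formula. ∎

**Example.** Let $G=SL_n$ and $\gcd(k,n)=1$. Galashin and Lam [GL] show that the top open positroid variety in $\mathrm{Gr}(k,n)$, an open Richardson variety, has total Betti number $2^{n-1}\frac1n\binom nk$. So the twisted Hochschild homology of $\mathcal O_q(SL_n)$ has a weight space of dimension $4^{n-1}\frac1n\binom nk$.

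**Comparison in rank one.** Let $G=SL_2$, with standard generators $a,b,c,d$. Let $\sigma(a)=q^{-N}a$ and $\sigma(b)=b$, where $N\geq2$. For exactly $N-1$ linked weights, all four Schubert cells are lines. For these,
$$\mathcal Q=\{(g,z_1,z_2):z_i\in\mathbb P^1\setminus\{\infty,g0\}\},$$
and $\mathcal H_0,\dots,\mathcal H_3$ have dimensions $1,2,2,1$. These weights account for the values $\dim HH_3^\sigma=N-1$ and $\dim HH_2^\sigma=2(N-1)$ found in [HK2]. Theorem B(3) likewise agrees with [HK2, Theorem 1.1].
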